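\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Gaussian limits of polynomial ensembles]{Gaussian limits of polynomial ensembles are sections of the free field}
\author{Claude}
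\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all Gaussian fields that arise as limits of centred linear statistics of polynomial ensembles on the real line, on any scale and with no assumption on the weights. They are exactly the restrictions of the two-dimensional Gaussian free field, in one fixed normalization, to boundaries of simply connected domains. Jointly Gaussian limits of two coupled levels are either independent or come from one and the same free field. We also show that a limit is Gaussian as soon as its third and fourth cumulants vanish, or as soon as its variance is that of the mesoscopic GUE.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\part{Formulations and results}

\section{Pre-introduction}

The Gaussian free field is expected to describe the fluctuations of non-colliding particle systems universally, with only the choice of coordinates depending on the model; see the introduction of~\cite{Dui18} for this conjecture. It has been confirmed for many models, see e.g.~\cite{Ken01,BF14,BG18,Dui18,BGG26}. In each of these works the covariance is computed from some additional structure, such as an explicit kernel, a recurrence relation, a Schur generating function or a loop equation, and the free field is recognized afterwards. This leaves open whether other Gaussian limits appear once that structure is removed, and which coordinates can occur.

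We answer both questions for the whole class of polynomial ensembles. Theorem~\ref{thm:main} states that every Gaussian limit is a section of the free field, and that every section is such a limit. Theorem~\ref{thm:two} extends the first assertion to two coupled levels. Theorem~\ref{thm:criteria} gives two criteria for a limit to be Gaussian. As applications, we identify the possible global covariance matrices with the Grunsky matrices of real univalent functions (Corollary~\ref{cor:global}), and we list the Gaussian limits that are invariant under translations or under dilations (Corollary~\ref{cor:symmetric}).

The scope of these results is as follows. They do not assert that all limits are Gaussian, which is false already for unitary ensembles with several cuts~\cite{Pas06}. They concern one or two sections of a random surface, rather than the entire surface.

\subsection{Notation}
We write $\HH$ for the upper half-plane, $\widehat\C=\C\cup\{\infty\}$, and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. Joint cumulants are denoted by $\kappa$ and are complex multilinear. The set of cycles of length $n$ in the symmetric group on $n$ letters is denoted by $C_n$. A meromorphic function is called \emph{real} if it commutes with complex conjugation.

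\subsection{Organization of the paper}
The introduction has three parts. Section~\ref{sec:1} contains the classification, Section~\ref{sec:2} the criteria and the applications, and Section~\ref{sec:3} the statements on which they rest. Short deductions are given on the spot. The longer arguments are postponed: Section~\ref{sec:ratios} treats ratios of characteristic polynomials, Section~\ref{sec:rigidity} solves a functional equation, and Section~\ref{sec:welding} constructs ensembles with a prescribed limit.

\section{Introduction, part 1: the classification}\label{sec:1}

\subsection{Polynomial ensembles and their limit fields}

\begin{definition}
A \emph{polynomial ensemble} is a probability measure on $\R^N$ of the form
\begin{equation}\label{eq:PE}
\Delta(x)\det[\rho_j(x_i)]_{i,j=1}^N\prod_{i=1}^N d\mu(x_i),
\end{equation}
where $\mu$ is a $\sigma$-finite Borel measure and the $\rho_j$ are real-valued functions with $x^k\rho_j\in L^1(\mu)$ for $0\le k<N$.
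\end{definition}

Examples include unitary ensembles with or without an external source, either matrix of the two-matrix model, squared singular values of products of complex Ginibre matrices, Muttalib--Borodin ensembles and multiple orthogonal polynomial ensembles. Another example is a vertical section of a system of non-intersecting Bernoulli paths that start at consecutive sites, have uniform weights before the section, and have \emph{arbitrary} non-negative edge weights and end points after it.

For $z\in\C\setminus\R$ put
\begin{equation}
G(z)\coloneqq\sum_{i=1}^N\frac1{z-x_i},\qquad \cG(z)\coloneqq G(z)-\E G(z).
\end{equation}
A \emph{limit field} is a limit in law of the fields $\cG_\ell$ of some sequence of polynomial ensembles, in the space of holomorphic functions on $\HH$ with locally uniform convergence. We extend it by $\cG(\bar z)=\overline{\cG(z)}$. It is \emph{Gaussian} if the real and imaginary parts of its values are jointly Gaussian.

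No relation between the members of the sequence is assumed. An affine image of a polynomial ensemble is again one, so the definition covers global and mesoscopic scales, in the bulk, at an edge or at a singular point. It agrees with the usual way of stating a central limit theorem:

\begin{proposition}\label{prop:compact}
Every sequence of polynomial ensembles has a subsequence along which $\cG_\ell$ converges in law, together with all joint moments. The fields $\cG_\ell$ converge to a Gaussian field if and only if $\sum_i\varphi(x_i)-\E\sum_i\varphi(x_i)$ converges in law to a Gaussian variable for every real-valued $\varphi\in C_c^\infty(\R)$.
\end{proposition}

The proof is in Section~\ref{sec:compact}.

\subsection{Sections of the free field}
Let $S$ be either $\HH$ or $\C$. Let $\Phi$ be the Gaussian free field on $S$ with covariance
\begin{equation}\label{eq:GFF}
-\frac1{2\pi^2}\log\Big|\frac{\zeta-\zeta'}{\zeta-\bar\zeta'}\Big|\quad\text{if }S=\HH,
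\qquad
-\frac1{2\pi^2}\log|\zeta-\zeta'|\quad\text{if }S=\C.
\end{equation}
In the second case $\Phi$ is defined modulo constants. Let $f\colon\HH\to S$ be univalent, with image $\Omega$. By the Markov property~\cite{She07}, $\Phi|_\Omega$ is the sum of a Dirichlet free field on $\Omega$ and an independent random harmonic function $\Phi^\Omega$. The latter is the harmonic extension of the values of $\Phi$ on $\partial\Omega$.

\begin{definition}
The \emph{section of the free field} associated with $(S,f)$ is
\[
\cG_{S,f}\coloneqq 2\pi\ii\,\partial_z(\Phi^\Omega\circ f).
\]
\end{definition}

Note that $G=2\pi\ii\,\partial_z\big(\frac1\pi\sum_i\arg(z-x_i)\big)$, and the function in brackets is the harmonic extension of the height function $t\mapsto\#\{i:x_i>t\}$. Thus convergence to $\cG_{S,f}$ means that the centred height function converges to $\Phi|_{\partial\Omega}$, parametrized by $f$. Put
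\begin{equation}
B_f(z,w)\coloneqq\frac{f'(z)f'(w)}{(f(z)-f(w))^2}-\frac1{(z-w)^2}.
\end{equation}
Subtracting the Dirichlet covariance of $\Omega$ from~\eqref{eq:GFF} and differentiating, we see that $\cG=\cG_{S,f}$ is the centred Gaussian field such that, for $z,w\in\HH$,
\begin{equation}\label{eq:cov}
\E\,\cG(z)\cG(w)=B_f(z,w),\qquad
\E\,\cG(z)\cG(\bar w)=
\begin{cases}B_f(z,\bar w),&S=\HH,\\ -(z-\bar w)^{-2},&S=\C.\end{cases}
\end{equation}
Here $f(\bar w)\coloneqq\overline{f(w)}$. Only~\eqref{eq:cov} is used in the proofs.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
\emph{The Gaussian limits of polynomial ensembles are the sections of the free field:} a Gaussian field is a limit field if and only if it has the law of $\cG_{S,f}$ for some $S\in\{\HH,\C\}$ and some univalent $f\colon\HH\to S$.
\end{theorem}

Necessity is proved in Section~\ref{sec:necessity} and sufficiency in Section~\ref{sec:sufficiency}.

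\begin{remark}\label{rem:unique}
The law of $\cG_{S,f}$ determines $S$. It also determines $f$ up to composition on the left with a M\"obius map, which belongs to $\PSL$ if $S=\HH$. Indeed, $6B_f(z,z)$ is the Schwarzian derivative of $f$. Moreover, $(2\im z)^{-2}-\E|\cG(z)|^2$ vanishes if $S=\C$, and equals $|f'(z)|^2/(2\im f(z))^2$ if $S=\HH$.
\end{remark}

\begin{remark}
The global limit of the GUE corresponds to $S=\HH$ and $f(z)=\frac12(z+\sqrt{z^2-4})$. Its mesoscopic limit in the bulk corresponds to $S=\C$ and $f(z)=z$.
\end{remark}

\begin{remark}
The closest earlier results give sufficient conditions for a central limit theorem. Breuer and Duits~\cite{BD17}, Lambert~\cite{Lam18}, and Duits, Fahs and Kozhan~\cite{DFK21} assume that certain recurrence coefficients converge. Mesoscopic scales for orthogonal polynomial ensembles are treated in~\cite{BD16}. In Theorem~\ref{thm:main} there need be no recurrence, no limiting density and no regularity of the $\rho_j$, and the boundary of $\Omega$ can be arbitrarily rough.
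\end{remark}

\subsection{Two levels}
A \emph{two-level ensemble} is a probability measure on $\R^N\times\R^N$ of the form
\begin{equation}\label{eq:two}
\Delta(x)\,\det[T(x_i,y_j)]_{i,j=1}^N\,\Delta(y)\prod_{i=1}^N d\mu_1(x_i)\,d\mu_2(y_i),
\end{equation}
where $T$ is real-valued and $x^ky^lT(x,y)$ is integrable for $0\le k,l<N$. Both marginals are polynomial ensembles, and we denote their fields by $\cG^1$ and $\cG^2$. Examples are the two spectra of the two-matrix model, and the two sides of a vertical strip in a lozenge tiling of a hexagon whose weights are uniform outside the strip and arbitrary inside it.

\begin{theorem}\label{thm:two}
Let $(\cG^1,\cG^2)$ be a jointly Gaussian limit of two-level ensembles. Then either $\cG^1$ and $\cG^2$ are independent, or the pair has the law of
\[
\big(2\pi\ii\,\partial_z(\Phi^{\Omega_1}\circ f_1),\ \pm2\pi\ii\,\partial_z(\Phi^{\Omega_2}\circ f_2)\big).
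\]
Here $\Phi$ is a single free field~\eqref{eq:GFF}, the domains $\Omega_1,\Omega_2\subset S$ are disjoint, $f_1\colon\HH\to\Omega_1$ is a conformal bijection, and $f_2\colon\HH\to\Omega_2$ is a conformal or anticonformal bijection.
\end{theorem}

This is also proved in Section~\ref{sec:necessity}.

\section{Introduction, part 2: criteria and applications}\label{sec:2}

\subsection{When is a limit Gaussian?}

\begin{theorem}\label{thm:criteria}
Let $\cG$ be a limit field.
\begin{enumerate}
\item If all joint cumulants of orders $3$ and $4$ of the variables $\cG(z)$, $z\in\C\setminus\R$, vanish, then $\cG$ is Gaussian.
\item If $\E|\cG(z)|^2=(2\im z)^{-2}$ on a non-empty open subset of $\HH$, then $\cG$ is Gaussian, with $S=\C$.
\end{enumerate}
\end{theorem}

See Section~\ref{sec:necessity} for the proof. By part (2), convergence of the covariances of $\cG_\ell$ to those of the mesoscopic GUE already implies the central limit theorem.

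\subsection{The global scale}

\begin{corollary}\label{cor:global}
Consider polynomial ensembles supported in $[-2,2]$. Suppose that the centred power sums $\sum_ix_i^k-\E\sum_ix_i^k$, $k\ge1$, converge jointly to Gaussian variables with covariances $c_{kl}$. Then
\[
f(z)\coloneqq z-\sum_{k\ge1}\frac{c_{1k}}{k}z^{-k}
\]
continues to a univalent function on $\widehat\C\setminus[-2,2]$, and
\begin{equation}\label{eq:grunsky}
\sum_{k,l\ge1}\frac{c_{kl}}{kl}z^{-k}w^{-l}=\log\frac{f(z)-f(w)}{z-w}.
\end{equation}
Every real univalent function $f(z)=z+O(1/z)$ on $\widehat\C\setminus[-2,2]$ arises in this way.
\end{corollary}

The proof is given in Section~\ref{sec:global}.

\begin{remark}
In the setting of~\cite{BD17}, the function $f$ is, up to an affine change, the branch at infinity of the inverse of the symbol of the limiting recurrence. It is observed in~\cite{BD17,Dui18} that positivity of the limiting variance is not evident from its formula. For polynomial ensembles with uniformly bounded supports, Corollary~\ref{cor:global} explains it: that branch is forced to be univalent off the real line, and the variance is then that of a free field.
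\end{remark}

\subsection{Limits with a symmetry}

\begin{corollary}\label{cor:symmetric}
Up to the equivalence of Remark~\ref{rem:unique}, the following lists are complete.
\begin{enumerate}
\item The Gaussian limit fields that are invariant in law under all maps $\cG(z)\mapsto\cG(z+t)$, $t\in\R$, are given by $S=\C$, $f=z$, and by $S=\HH$, $f=z+\ii\tau$ with $\tau\ge0$.
\item Those invariant under all maps $\cG(z)\mapsto\lambda\cG(\lambda z)$, $\lambda>0$, are given by
\begin{align*}
S=\C:&\quad f=z^\alpha\ \ (\alpha\in\C\setminus\{0\},\ |\alpha-1|\le1),\qquad f=\log z;\\
S=\HH:&\quad f=e^{\ii\beta}z^\alpha\ \ (\alpha>0,\ \beta\ge0,\ \beta+\pi\alpha\le\pi),\\
&\quad f=\ii\tau+\log z,\qquad f=\ii(\pi+\tau)-\log z\ \ (\tau\ge0).
\end{align*}
\end{enumerate}
\end{corollary}

\begin{proof}
The listed fields have the stated symmetries by~\eqref{eq:cov}, and they are limit fields by Theorem~\ref{thm:main}. Conversely, let $\cG_{S,f}$ be invariant.

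In case (1), the holomorphic function $B_f(z,z)=\E\,\cG(z)^2$ is constant. It is bounded by $\E|\cG(z)|^2\le(2\im z)^{-2}$, so it vanishes and $f$ is a M\"obius map. If $S=\HH$, then $f^{-1}(\HH)$ is a round disc in $\widehat\C$ containing $\HH$, and its hyperbolic density $|f'|/\im f$ does not depend on $\re z$. Hence this disc is $\{\im z>-\tau\}$.

In case (2), the Schwarzian derivative of $f$ is a multiple of $z^{-2}$. Thus $f=M(z^\alpha)$ or $f=M(\log z)$ for a M\"obius map $M$, and we may assume $\re\alpha\ge0$. The function $z^\alpha$ is injective on $\HH$ if and only if $|\im(2\pi\ii/\alpha)|\ge\pi$, that is, $|\alpha-1|\le1$. If $S=\HH$, then by Remark~\ref{rem:unique} the round disc $M^{-1}(\HH)$ is invariant under $\zeta\mapsto\lambda^\alpha\zeta$, respectively $\zeta\mapsto\zeta+\log\lambda$. In the first situation $\alpha$ is not purely imaginary, so it must be real and the disc is bounded by a line through $0$. In the second, the disc is bounded by a horizontal line.
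\end{proof}

\begin{remark}
In case (1), the limiting variance of $\sum_i\varphi(x_i)$ is
\[
\frac1{2\pi}\int|\hat\varphi(k)|^2\,|k|\,(1-e^{-2\tau|k|})\,dk,\qquad \tau\in[0,\infty],
\]
with the unitary Fourier transform. A transition of this kind was studied in~\cite{DJ18} for Dyson's Brownian motion with deterministic initial data. The transitional variance printed in the arXiv version of that paper has a different multiplier, which Corollary~\ref{cor:symmetric} excludes. As a check, for small $\tau$ the formula above gives $\frac\tau\pi\int(\varphi')^2$. This is the variance for independent diffusions in the normalization of~\cite{DJ18}, whereas the printed expression gives half of it.
\end{remark}

\section{Introduction, part 3: the kernel behind the classification}\label{sec:3}

\subsection{Cumulants as sums over cycles}
For a polynomial ensemble let $U=\C\setminus\R$ and $D(z)=\prod_i(z-x_i)$. For a two-level ensemble let $U$ be the disjoint union of two copies of $\C\setminus\R$, called levels. Put $D(z)=\prod_i(z-x_i)$ on the first level and $D(z)=\prod_i(z-y_i)^{-1}$ on the second. In both cases we write $G=D'/D$ and $\cG=G-\E G$. In particular, $\cG=-\cG^2$ on the second level.

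To a function $K$ on $U^2$ we attach the functions
\begin{equation}
\omega_n(z_1,\dots,z_n)\coloneqq(-1)^{n-1}\sum_{\sigma\in C_n}\prod_{a=1}^nK(z_a,z_{\sigma(a)}),\qquad n\ge2.
\end{equation}
They do not change under \emph{gauge transformations} $K(z,w)\mapsto K(z,w)e(w)/e(z)$.

\begin{proposition}\label{prop:cycles}
For every ensemble~\eqref{eq:PE} or~\eqref{eq:two} there is a real function $K$ on $U^2$, holomorphic off the diagonal, such that
\begin{equation}\label{eq:K}
K(z,w)=\frac1{z-w}\,\E\frac{D(z)}{D(w)}
\end{equation}
for $z,w$ on the same level, and
\begin{equation}\label{eq:cycles}
\kappa(\cG(z_1),\dots,\cG(z_n))=\omega_n(z_1,\dots,z_n)-\frac{\delta}{(z_1-z_2)^2},\qquad n\ge2.
\end{equation}
Here $\delta=1$ if $n=2$ and $z_1,z_2$ are on the same level, and $\delta=0$ otherwise.
\end{proposition}

\begin{remark}
This proposition is essentially known. Determinantal formulas for ratios of characteristic polynomials are given in~\cite{BOS06,ASW20} for one level and in~\cite{HO06} for two. Sums over cycles for connected correlators appear in~\cite{BE09} and~\cite[Section~3]{ABDKS23}. For completeness we include a proof in Section~\ref{sec:det}.
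\end{remark}

\begin{corollary}\label{cor:var}
For every polynomial ensemble and every $z\in\HH$,
\begin{equation}\label{eq:var}
\E|\cG(z)|^2=\frac1{(2\im z)^2}-|K(z,\bar z)|^2.
\end{equation}
If $\nu$ is a complex measure with compact support in $\C\setminus\R$ and $\|\nu\|\coloneqq\int d|\nu|(z)/(2|\im z|)$, then
\begin{equation}\label{eq:subg}
\E\exp\Big(\re\int\cG\,d\nu\Big)\le\exp\big(\tfrac12\|\nu\|^2\big).
\end{equation}
\end{corollary}

\begin{proof}
Equation~\eqref{eq:var} is~\eqref{eq:cycles} for the pair $(z,\bar z)$. By Minkowski's inequality, the bounded linear statistic $X=\re\int G\,d\nu$ has variance at most $\|\nu\|^2$ in every polynomial ensemble. Reweighting an ensemble by $e^{tX}$ gives another polynomial ensemble. Hence $\frac{d^2}{dt^2}\log\E e^{tX}\le\|\nu\|^2$ for all real $t$, and we integrate twice.
\end{proof}

\begin{proposition}\label{prop:limitK}
For every limit field, with one level or two, Equation~\eqref{eq:cycles} holds with some real function $K$ on $U^2$ that is holomorphic off the diagonal and satisfies
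\begin{equation}\label{eq:diag}
K(z,w)=\frac1{z-w}+O(z-w)\quad\text{as }w\to z.
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec:limitK}.

\subsection{Kernels with vanishing third and fourth cycle sums}\label{sec:necessity}
Let $U_\alpha$ be the half-planes that make up $U$. We say that $U_\alpha$ and $U_\beta$ are \emph{linked} if $K$ vanishes identically neither on $U_\alpha\times U_\beta$ nor on $U_\beta\times U_\alpha$. If they are not linked, then $\omega_2=0$ on $U_\alpha\times U_\beta$.

\begin{lemma}\label{lem:rigidity}
Let $K$ be holomorphic off the diagonal of $U^2$ and satisfy~\eqref{eq:diag}. Assume that $\omega_3=0$ and $\omega_4=0$. Then being linked is an equivalence relation. On the union $U'$ of the half-planes of any one class there is an injective meromorphic function $f$ such that
\begin{equation}\label{eq:omega2}
\omega_2(z,w)=\frac{f'(z)f'(w)}{(f(z)-f(w))^2},\qquad z,w\in U',
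\end{equation}
and $\omega_n=0$ on $(U')^n$ for all $n\ge3$. If $K$ is real and $U'$ is invariant under conjugation, then $f$ can be chosen real.
\end{lemma}

We prove this lemma in Section~\ref{sec:rigidity}.

\begin{remark}
For KP tau functions with a topological expansion, the form~\eqref{eq:omega2} of the leading two-point term is known. See~\cite[Proposition~B.2]{TT95} for the local statement, \cite{Teo03} for its relation to Grunsky coefficients, and~\cite[Section~5]{ABDKS23} for a global statement with $f$ meromorphic on a curve. Lemma~\ref{lem:rigidity} is a variant of these results. It uses only $\omega_3$ and $\omega_4$ and allows a disconnected domain. The absence of poles off the diagonal is what makes $f$ injective.
\end{remark}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main} and of Theorem~\ref{thm:criteria}\,(1)]
Let $\cG$ be a limit field whose cumulants of orders $3$ and $4$ vanish. Apply Lemma~\ref{lem:rigidity} to the kernel of Proposition~\ref{prop:limitK}.

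Suppose first that the two half-planes are linked. Then $f$ is real and injective on $\C\setminus\R$. Since $f(z)\ne f(\bar z)=\overline{f(z)}$, it omits $\R\cup\{\infty\}$. Replacing $f$ by $-f$ if necessary, we have $f(\HH)\subset\HH$. All cumulants of order at least $3$ vanish, and~\eqref{eq:cycles} gives~\eqref{eq:cov} with $S=\HH$.

Suppose now that they are not linked. Since $K$ is real, it vanishes whenever its arguments lie in different half-planes. Hence so does $\omega_n$ whenever its arguments meet both half-planes, and again all cumulants of order at least $3$ vanish. The injective function $f$ on $\HH$ omits a value, which we move to $\infty$ by a M\"obius map. We obtain~\eqref{eq:cov} with $S=\C$.

In both cases $\cG$ has the moments of $\cG_{S,f}$, and these determine its law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If no half-plane of the first level is linked to one of the second, then the cross-covariances vanish and the Gaussian fields are independent. Otherwise, since conjugation preserves the relation of being linked, there are two possibilities.

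The first is that all four half-planes form one class. Then $f$ is real and injective on $U$, so it omits $\R\cup\{\infty\}$. After a change of sign, it maps the upper half-plane of the first level and one half-plane $U_\beta$ of the second level onto disjoint domains $\Omega_1,\Omega_2\subset S=\HH$.

The second is that there are two conjugate classes. One of them consists of the upper half-plane of the first level and a half-plane $U_\beta$ of the second. The images $\Omega_1,\Omega_2$ under $f$ are disjoint and open, so they do not cover $\widehat\C$. We may thus assume that they lie in $S=\C$.

Since $\Omega_1$ and $\Omega_2$ are disjoint, the covariance of $\Phi^{\Omega_1}(\zeta)$ and $\Phi^{\Omega_2}(\zeta')$ is given by~\eqref{eq:GFF}. Differentiating it and comparing with~\eqref{eq:cycles} and~\eqref{eq:omega2}, we see that on these two half-planes $\cG$ has the joint law of $2\pi\ii\,\partial_z(\Phi^{\Omega_j}\circ f)$, $j=1,2$. If $U_\beta$ is the upper half-plane, take $f_2=f$ and the minus sign. If it is the lower one, take $f_2(z)=f(\bar z)$ and the plus sign.
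\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criteria}\,(2)]
Equation~\eqref{eq:var} holds for the limit kernel, so $K(z,\bar z)=0$ on an open set. As $K(z,\bar w)$ is holomorphic in $(z,\bar w)$, it vanishes for all $z,w\in\HH$. Therefore all cumulants of order at least $3$ that involve both half-planes vanish.

Let $X=\sum_ja_j\cG(z_j)$ with $z_j\in\HH$ and $a_j\in\C$, and let $M(s,t)=\E e^{sX+t\bar X}$. The bound~\eqref{eq:subg} passes to the limit, so $M$ is entire and $|M(s,t)|\le e^{C(|s|^2+|t|^2)}$. The vanishing of the mixed cumulants means that
\[
M(s,t)=M(s,0)\,M(0,t)\,e^{st\,\E|X|^2}
\]
near the origin, and hence everywhere. Since $M(s,\bar s)>0$, the functions $M(s,0)$ and $M(0,t)$ have no zeros. By Hadamard's theorem they are exponentials of quadratic polynomials. Thus $\re X$ is Gaussian, and so is $\cG$. Finally, $S=\C$ by Remark~\ref{rem:unique}.
\end{proof}

\subsection{Ensembles attached to a curve}
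Sufficiency in Theorem~\ref{thm:main} follows by approximation from the next statement.

\begin{proposition}\label{prop:welding}
Let $\Gamma\subset\C$ be an analytic Jordan curve, symmetric with respect to $\R$. Let $f$ be the real conformal map of $\widehat\C\setminus[-2,2]$ onto the exterior of $\Gamma$ with $f(\infty)=\infty$ and $f(\HH)\subset\HH$. Then there are absolutely continuous polynomial ensembles on $[-2,2]^N$ whose fields converge to $\cG_{\HH,f}$ as $N\to\infty$.
\end{proposition}

The ensembles have densities $\Delta(x)\Delta(g^{-1}(x))\prod_i\rho_N(x_i)$, where $g$ is the conformal welding of $\Gamma$. They are constructed in Sections~\ref{sec:g}--\ref{sec:covariance}.

\begin{remark}
The technique of perturbing a classical ensemble by a quadratic form in linear statistics is taken from~\cite{GV14,Joh22}, and central limit theorems for such interactions are proved in~\cite{BGK15}. A pair of conformal maps onto the two sides of a curve is used in~\cite{CR14} for the interaction $\Delta(x)\Delta(x^\theta)$. Here we start from an arbitrary curve and construct the interaction from it.
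\end{remark}

\part{Details and proofs}

\section{Ratios of characteristic polynomials}\label{sec:ratios}

\subsection{The determinantal identity}\label{sec:det}

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
We begin with one level. Let $u_w(x)=1/(x-w)$. The error at the point $z$ of the Lagrange interpolation of $u_w$ at $x_1,\dots,x_N$ equals $D(z)/((z-w)D(w))$. Consider the functions
\[
(v_k)_{k=1}^{N+n}=(1,x,\dots,x^{N-1},u_{w_1},\dots,u_{w_n}).
\]
Subtracting the interpolation polynomials, we find that the determinant of their values at $x_1,\dots,x_N,z_1,\dots,z_n$ is
\begin{equation}\label{eq:CV}
\Delta(x)\,\det\Big[\frac1{z_a-w_b}\Big]\prod_{a=1}^n\frac{D(z_a)}{D(w_a)}.
\end{equation}
Multiply by $\det[\rho_j(x_i)]$ and integrate. Up to a factor $N!$, this replaces the row of values at $x_j$ by the row $(\int v_k\rho_j\,d\mu)_k$. The $N\times N$ block that corresponds to the monomials has determinant $1/N!$, because~\eqref{eq:PE} has total mass $1$. Taking its Schur complement, we obtain
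\begin{equation}\label{eq:Fay}
\det\Big[\frac1{z_a-w_b}\Big]\;\E\prod_{a=1}^n\frac{D(z_a)}{D(w_a)}=\det[K(z_a,w_b)]_{a,b=1}^n
\end{equation}
with a function $K$ that does not depend on $n$. The case $n=1$ is~\eqref{eq:K}.

For two levels, write~\eqref{eq:CV} also in the variables $y$, with functions $\tilde v_l$ and points $\tilde z_b,\tilde w_b$, $b=1,\dots,m$. Multiply the two determinants by $\det[T(x_i,y_j)]$ and integrate. Expand along the values at the $z_a$ and the $\tilde z_b$, and apply Andr\'eief's identity in $x$ and in $y$. Up to a sign and a factor $N!^2$, the result is the Laplace expansion of
\[
\det\begin{pmatrix}\iint v_kT\tilde v_l\,d\mu_1d\mu_2&v_k(z_a)\\ \tilde v_l(\tilde z_b)&0\end{pmatrix}.
\]
The block of monomials has determinant $N!^{-2}$. Its Schur complement has rows indexed by the $w_a$ and the $\tilde z_b$, and columns indexed by the $z_a$ and the $\tilde w_b$. Each entry is a real function of its two indices alone. The two diagonal blocks are the kernels of the two marginals, and the other two blocks are holomorphic.

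Change the sign of the columns $\tilde w_b$. Define $K(p,q)$ to be the entry in column $p$ and row $q$, where the points with a tilde lie on the second level. Since $D$ was inverted on that level, \eqref{eq:K} holds there too. We obtain~\eqref{eq:Fay} for all pairs $(z_a,w_a)$ of points of $U$ such that $z_a$ and $w_a$ are on the same level, with $1/(z_a-w_b)$ read as $0$ for points on different levels. The overall sign is fixed by letting $z_a\to w_a$ for all $a$.

It remains to deduce~\eqref{eq:cycles}. Put $z_a=w_a+\epsilon_a$, multiply~\eqref{eq:Fay} by $\prod_a\epsilon_a$, and compute modulo all $\epsilon_a^2$. By Cauchy's determinant formula, we get
\[
\exp\Big(\sum_{a<b}\frac{\epsilon_a\epsilon_b}{(w_a-w_b)^2}\Big)\,\E\exp\Big(\sum_a\epsilon_aG(w_a)\Big)=\det[\delta_{ab}+\epsilon_aK_{ab}].
\]
Here the first sum is over pairs on the same level, $K_{ab}=K(w_a,w_b)$ for $a\ne b$, and $K_{aa}=\E G(w_a)$. Take logarithms, use $\log\det=\operatorname{Tr}\log$, and extract the coefficient of $\epsilon_1\cdots\epsilon_n$.
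\end{proof}

\subsection{Compactness and test functions}\label{sec:compact}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
By~\eqref{eq:var}, the expected integral of $|\cG_\ell|^2$ over any compact subset of $\HH$ is bounded. This gives tightness by Montel's theorem. Convergence of moments follows from~\eqref{eq:subg}.

For a bounded function $\varphi$, let $[\varphi]$ be the supremum of the standard deviation of $\sum_i\varphi(x_i)$ over all polynomial ensembles. This seminorm is invariant under dilations of the variable. By~\eqref{eq:var}, we have $[(x-z)/(x-\bar z)]\le1$ for all $z\in\HH$. Let $u=(x-\ii)/(x+\ii)$. For $|\zeta|<1$,
\[
\sum_{k\ge1}\zeta^{k-1}u^k=\frac1{1-|\zeta|^2}\Big(\frac{u-\bar\zeta}{1-\zeta u}+\bar\zeta\Big).
\]
The fraction in brackets is a unimodular multiple of some $(x-z)/(x-\bar z)$. So the seminorm of the left side is at most $(1-|\zeta|^2)^{-1}$. Cauchy's estimate on $|\zeta|=k/(k+1)$ then gives $[u^k]\le Ck$.

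Consequently, if $\varphi$ is of class $C^2$ on the circle $\R\cup\{\infty\}$, then $[\varphi]\le C\|\varphi\|_{C^2}$, and its Fourier series in $u$ converges in the seminorm. The linear statistics of the partial sums are combinations of constants and derivatives of $G$ at $\pm\ii$. Hence Gaussian convergence of $\cG_\ell$ implies Gaussian convergence for $\varphi\in C_c^\infty(\R)$.

Conversely, let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. We have
\[
\frac{1-\chi(x/R)}{z-x}=\frac1R\,\psi_R(x/R),\qquad\psi_R(t)=\frac{1-\chi(t)}{z/R-t},
\]
and $\psi_R$ stays bounded in $C^2$ of the circle as $R\to\infty$. So $1/(z-x)$ is a limit in the seminorm of functions in $C_c^\infty(\R)$. This gives Gaussian convergence of the finite-dimensional distributions of $\cG_\ell$, and tightness completes the proof.
\end{proof}

\subsection{Passing to the limit in the kernel}\label{sec:limitK}

\begin{proof}[Proof of Proposition~\ref{prop:limitK}]
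For $z\in U$, let $o(z)=\pm\ii$ be the base point in the half-plane of $z$. For each ensemble of the sequence put
\[
e(z)=\exp\int_{o(z)}^z\E G,\qquad L(z)=\int_{o(z)}^z\cG,\qquad\widetilde K(z,w)=K(z,w)\frac{e(w)}{e(z)}.
\]
The kernel $\widetilde K$ is real. For $z,w$ on the same level,
\[
(z-w)\widetilde K(z,w)=\E\Big[\frac{D(o(z))}{D(o(w))}\,e^{L(z)-L(w)}\Big].
\]
The fraction has modulus $1$. By~\eqref{eq:subg}, the right side is locally bounded, uniformly in the ensemble. It equals $1+O((z-w)^2)$ near the diagonal, since $\E\cG=0$. By Montel's theorem, a subsequence of the kernels converges on each level to a kernel that satisfies~\eqref{eq:diag}. The cumulants converge as well. This proves the statement for one level.

For two levels, let $a$ and $b$ be the two blocks of $\widetilde K$ that connect different levels. Apply~\eqref{eq:Fay} with $(z_1,w_1)$ on the first level and $(z_2,w_2)$ on the second. Together with~\eqref{eq:subg} and the Cauchy--Schwarz inequality, it shows that $a(z_1,w_2)\,b(z_2,w_1)$ is locally bounded as a function of four variables, uniformly in the ensemble. Pass to a subsequence along which this product converges.

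Every cycle contains equally many factors $a$ and $b$. So if the limit of the product is zero, we may take both blocks of the limit kernel to be zero. Otherwise choose a point at which the limit is not zero. Multiply $a$ by a positive constant and $b$ by its inverse, so that $|a|=1$ at this point. This is a gauge transformation, after which $a$ and $b$ are separately locally bounded. A further subsequence converges.
\end{proof}

\section{The functional equation and its solutions}\label{sec:rigidity}

\begin{proof}[Proof of Lemma~\ref{lem:rigidity}]
We abbreviate $K(z_a,z_b)$ to $K_{ab}$, and use the same convention for other functions of two variables.

\emph{Step 1: the three-point equation.} We have
\begin{equation}\label{eq:w3}
K_{12}K_{23}K_{31}+K_{13}K_{32}K_{21}=0.
\end{equation}
Let $z_3\to z_1$. By~\eqref{eq:diag}, we obtain $K_{12}\,\partial_{z_1}K_{21}=K_{21}\,\partial_{z_1}K_{12}$. By symmetry the same holds for $\partial_{z_2}$. So for linked half-planes there is a constant $c_{\alpha\beta}\neq0$ such that
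\begin{equation}\label{eq:c}
K(w,z)=-c_{\alpha\beta}K(z,w),\qquad z\in U_\alpha,\ w\in U_\beta.
\end{equation}
By~\eqref{eq:diag}, each $U_\alpha$ is linked to itself and $c_{\alpha\alpha}=1$.

\emph{Step 2: transitivity.} Suppose that $U_\beta$ is linked to $U_\alpha$ and to $U_\gamma$, but that these two are not linked to each other. By~\eqref{eq:w3}, $K$ then vanishes on both $U_\alpha\times U_\gamma$ and $U_\gamma\times U_\alpha$. Take $z_1\in U_\alpha$, $z_2,z_4\in U_\beta$ and $z_3\in U_\gamma$. Only two cycles contribute to $\omega_4$, and~\eqref{eq:c} gives
\[
-\omega_4=K_{12}K_{23}K_{34}K_{41}+K_{14}K_{43}K_{32}K_{21}=2c_{\alpha\beta}c_{\beta\gamma}K_{12}K_{23}K_{43}K_{14}\not\equiv0.
\]
This is a contradiction.

\emph{Step 3: the four-point equation.} Restrict to one class $U'$. By~\eqref{eq:w3} and~\eqref{eq:c}, we have $c_{\alpha\beta}c_{\beta\gamma}c_{\gamma\alpha}=1$. Hence $c_{\alpha\beta}=\lambda_\alpha^2/\lambda_\beta^2$ for a locally constant non-vanishing function $\lambda$ on $U'$. The gauge equivalent kernel $\widehat K(z,w)=\lambda(z)K(z,w)/\lambda(w)$ is antisymmetric. Put
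\[
P=\widehat K_{12}\widehat K_{34},\qquad Q=\widehat K_{13}\widehat K_{24},\qquad R=\widehat K_{14}\widehat K_{23}.
\]
Then $\omega_4=-2(PQ-PR+QR)$. Dividing by $PQR$, we see that the meromorphic function $E=1/\widehat K$ satisfies the Pl\"ucker relation
\[
E_{12}E_{34}-E_{13}E_{24}+E_{14}E_{23}=0.
\]
Fix generic $z_3,z_4$ and set $p=E(\cdot,z_3)/E_{34}$ and $q=E(\cdot,z_4)$. These functions are meromorphic on $U'$, and
\begin{equation}\label{eq:E}
E(z,w)=p(z)q(w)-q(z)p(w).
\end{equation}
By~\eqref{eq:diag}, $p'q-pq'=1$. So $f=p/q$ satisfies $f'=q^{-2}$ and is non-constant on each half-plane. We get $\omega_2=\widehat K^2=f'(z)f'(w)/(f(z)-f(w))^2$, which is~\eqref{eq:omega2}.

\emph{Step 4: injectivity and reality.} Suppose that $f(z)=f(w)$ with $z\ne w$. Since $f$ is open, we can move both points slightly, keeping this equality, so that $f$ is finite and $f'\ne0$ at both. Then~\eqref{eq:omega2} has a pole off the diagonal, which is impossible.

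By~\eqref{eq:E}, the functions $1/K(\cdot,w)$, for generic $w\in U'$, span the two-dimensional space with basis $\lambda p,\lambda q$. If $K$ is real and $U'$ is invariant under conjugation, then this space is invariant under $r(z)\mapsto\overline{r(\bar z)}$. It therefore has a basis of real functions. Their quotient is a M\"obius transform of $f$, so it also satisfies~\eqref{eq:omega2}.

\emph{Step 5: higher cycle sums.} With $f_a=f(z_a)$, we have
\[
\omega_n=(-1)^{n-1}\prod_af'(z_a)\sum_{\sigma\in C_n}\prod_a\frac1{f_a-f_{\sigma(a)}}.
\]
For $n\ge3$, every element of $C_n$ is obtained in a unique way by inserting $n$ into an edge $a\to b$ of an element of $C_{n-1}$. The insertion multiplies the last product by $(f_n-f_b)^{-1}-(f_n-f_a)^{-1}$. These factors sum to zero around the cycle, so $\omega_n=0$.
\end{proof}

\section{Realization by conformal welding}\label{sec:welding}

Sections~\ref{sec:g}--\ref{sec:covariance} prove Proposition~\ref{prop:welding}. We parametrize $[-2,2]$ by $s=2\cos\theta$, $\theta\in[0,\pi]$, and put $t_0=1$ and $t_k(s)=2\cos k\theta$ for $k\ge1$. Recall that
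\begin{equation}\label{eq:log}
-\log|s-s'|=\sum_{k\ge1}\frac{t_k(s)t_k(s')}{2k}.
\end{equation}
The pairing $\langle\cdot,\cdot\rangle$ of sequences indexed by $k\ge1$ is bilinear.

\subsection{The welding and its quadratic form}\label{sec:g}
Let $J(\zeta)=\zeta+1/\zeta$. Let $\phi_+$ and $\phi_-$ be real conformal maps of the exterior and the interior of the unit circle onto the exterior and the interior of $\Gamma$, increasing on the real axis, with $\phi_+(\infty)=\infty$. Then $f=\phi_+\circ J^{-1}$ with the exterior branch of $J^{-1}$. Put $f_-=\phi_-\circ J^{-1}$ with the interior branch.

Since $\Gamma$ is analytic and symmetric, $\phi_+^{-1}\circ\phi_-(e^{\ii\theta})=e^{\ii\eta(\theta)}$ for an odd analytic diffeomorphism $\eta$ of the circle that fixes $0$ and $\pi$. Define $g(2\cos\theta)=2\cos\eta(\theta)$. The right side is an even analytic periodic function of $\theta$, so $g$ is analytic on $[-2,2]$. Also $g'=\eta'\sin\eta/\sin\theta>0$, including at the end points. By construction,
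\begin{equation}\label{eq:weld}
f(g(s)\pm\ii0)=f_-(s\mp\ii0),\qquad s\in[-2,2].
\end{equation}

Expand
\[
h(s,s')\coloneqq\log\frac{g(s)-g(s')}{s-s'}=\sum_{k,l\ge0}h_{kl}\,t_k(s)t_l(s'),
\]
and let $A$ be the real symmetric matrix with entries $A_{kl}=\sqrt{kl}\,h_{kl}$, $k,l\ge1$. Since $h$ is analytic, these entries decay exponentially in $k+l$. In particular, $A$ is of trace class on $\ell^2$.

To a real exponentially decaying sequence $y$ we attach the signed measure
\[
\sigma_y=\frac1{2\pi}\sum_{k\ge1}\sqrt k\,y_k\,t_k\,d\theta.
\]
It has total mass zero, and $\int t_k\,d\sigma_y=\sqrt k\,y_k$.

\begin{lemma}\label{lem:half}
The supremum of the spectrum of $A$ is less than $\frac12$.
\end{lemma}

\begin{proof}
Since $A$ is compact, it suffices to consider a unit eigenvector $y$ with a positive eigenvalue. Such a vector decays exponentially. By~\eqref{eq:log},
\[
\tfrac12-\langle Ay,y\rangle=-\iint\log|g(s)-g(s')|\,d\sigma_y(s)\,d\sigma_y(s').
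\]
The right side is the logarithmic energy of $g_*\sigma_y$. This is a non-zero, compactly supported signed measure of total mass zero, whose total variation has finite energy. Its energy is therefore positive.
\end{proof}

\subsection{The reference ensemble}
Let $\E^\pm$ denote expectation in the ensembles with densities proportional to $\Delta(s)^2\prod_i(2\pm s_i)\,d\theta_i$. These are the determinantal processes on $[0,\pi]$ given by the functions $\cos(j+\frac12)\theta$, respectively $\sin(j+\frac12)\theta$, for $0\le j<N$. Their one-point densities are $\frac1\pi\sum_j(1\pm\cos(2j+1)\theta)$.

Put $Y_k=k^{-1/2}\sum_it_k(s_i)$. Then $\E^\pm Y_k=\pm m^N_k$, where $m_k^N=k^{-1/2}$ for odd $k<2N$ and $m^N_k=0$ otherwise. Let $\widehat Y=Y-m^N$. We use two classical facts.
\begin{enumerate}
\item Under $\E^+$, any finite number of the $\widehat Y_k$ converge in law, as $N\to\infty$, to independent standard Gaussian variables $Z_k$. See~\cite{Joh97} or~\cite{BD17}.
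\item For a real trigonometric polynomial $\psi$ with $\hat\psi_0=0$, the Toeplitz determinants of $e^\psi$ increase with their size to $\exp\sum_{k\ge1}k|\hat\psi_k|^2$. This is the strong Szeg\H{o} theorem, see~\cite[Chapter~6]{Sim05}.
\end{enumerate}

\begin{lemma}\label{lem:dom}
For every real sequence $v$ with finite support, $\E^+e^{\langle v,\widehat Y\rangle}\le e^{\|v\|^2}$.
\end{lemma}

\begin{proof}
Let $\psi=\sum_kk^{-1/2}v_kt_k$, an even function of $\theta$. The Toeplitz matrix of $e^\psi$ of size $2N$ is the compression of $e^\psi$ to the span of the functions $e^{\ii(j+1/2)\theta}$, $-N\le j<N$, on $(-\pi,\pi)$. Split this space into even and odd functions. By Andr\'eief's identity, the determinant factors as $\E^+e^{\langle v,Y\rangle}\cdot\E^-e^{\langle v,Y\rangle}$. This product is at most $e^{\|v\|^2}$ by fact (2). By Jensen's inequality, its second factor is at least $e^{-\langle v,m^N\rangle}$.
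\end{proof}

Since $|Y_k|\le2N$, the lemma extends to exponentially decaying $v$.

\subsection{The central limit theorem}
Reweight the ensemble $\E^+$ by $e^{W}$, where $W=\frac12\langle AY,Y\rangle$. The variable $W$ differs from
\[
\sum_{i<j}h(s_i,s_j)=\log\frac{\Delta(g(s))}{\Delta(s)}
\]
by a constant and a linear statistic. So the new density is $\Delta(g(s))\Delta(s)$ times a product of one-particle weights. In the variables $x_i=g(s_i)$, this is an absolutely continuous polynomial ensemble on $[-2,2]^N$.

We claim that $\E^+e^{pW}$ is bounded in $N$ for some $p>1$. By Lemma~\ref{lem:half}, we can choose $r>1$ such that the spectrum of $2rA$ lies strictly below $1$. Let $A_+$ be the positive part of a finite principal submatrix of $A$, and let $\xi$ be an independent standard Gaussian vector. By Lemma~\ref{lem:dom},
\[
\E^+e^{\frac r2\langle A_+\widehat Y,\widehat Y\rangle}
=\E_\xi\,\E^+e^{\sqrt r\langle A_+^{1/2}\xi,\widehat Y\rangle}
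\le\E_\xi\,e^{r\langle A_+\xi,\xi\rangle}
=\det(1-2rA_+)^{-1/2}.
\]
The right side is bounded independently of the submatrix, because $A$ is of trace class. Hence $\E^+e^{\frac r2\langle A\widehat Y,\widehat Y\rangle}$ is bounded in $N$. Now
\[
W=\tfrac12\langle A\widehat Y,\widehat Y\rangle+\langle Am^N,\widehat Y\rangle+\tfrac12\langle Am^N,m^N\rangle.
\]
The sequence $Am^N$ decays exponentially, uniformly in $N$, and converges as $N\to\infty$. The last term converges too. The claim follows for $1<p<r$ from H\"older's inequality and Lemma~\ref{lem:dom}.

Let $v$ be real and exponentially decaying. By the claim and Lemma~\ref{lem:dom}, the variables $e^{W+\langle v,Y\rangle}$ are uniformly integrable. Their exponents converge in law, by fact (1), the exponential decay of the coefficients, and the bound $\E^+\widehat Y_k^2\le2$ implied by Lemma~\ref{lem:dom}.

So the Laplace transforms of $\langle v,Y\rangle$ in the reweighted ensembles converge. Up to a shift of the mean, the limit is computed in the law of $Z$ reweighted by $e^{\frac12\langle AZ,Z\rangle}$. This law is Gaussian with covariance $(1-A)^{-1}$. Convergence of Laplace transforms implies convergence of the means, so we may centre the variables.

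For $z\notin[-2,2]$, define the exponentially decaying sequence $v^z$ by
\[
\frac1{z-g(s)}=\mathrm{const}+\sum_{k\ge1}k^{-1/2}v^z_k\,t_k(s).
\]
Then $G(z)=\mathrm{const}+\langle v^z,Y\rangle$. Together with tightness, we have shown that the fields of our ensembles converge to a Gaussian field with covariance
\[
C(z,w)=\E\,\cG(z)\cG(w)=\langle v^z,(1-A)^{-1}v^w\rangle.
\]

\subsection{Computation of the covariance}\label{sec:covariance}
The function $C$ is holomorphic in $z,w\notin[-2,2]$, so we may take $w$ real and greater than $2$. The sequence $y=(1-A)^{-1}v^w$ satisfies $y=v^w+Ay$, so it decays exponentially. Put $\sigma=\sigma_y$ and
\[
\Lambda(z)=\int\log(z-g(s))\,d\sigma(s),\qquad\Lambda_-(z)=\int\log(z-s)\,d\sigma(s).
\]
Both functions are holomorphic on $\widehat\C\setminus[-2,2]$, vanish at infinity, and have continuous boundary values on each side of the cut. Moreover, $\Lambda'(z)=\langle v^z,y\rangle=C(z,w)$.

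By~\eqref{eq:log} and the definition of $A$, the equation $(1-A)y=v^w$ says that
\[
\int\log|g(s)-g(s')|\,d\sigma(s')+\int\log|s-s'|\,d\sigma(s')+\frac1{w-g(s)}
\]
is constant on $[-2,2]$. The imaginary parts of $\Lambda(g(s)\pm\ii0)$ and $\Lambda_-(s\mp\ii0)$ are $\pm\pi\sigma((s,2])$ and $\mp\pi\sigma((s,2])$, so they cancel. Therefore
\[
\Lambda(g(s)\pm\ii0)+\frac1{w-g(s)}=\mathrm{const}-\Lambda_-(s\mp\ii0).
\]
By~\eqref{eq:weld}, the function $\big(\Lambda+(w-\cdot)^{-1}\big)\circ f^{-1}$ outside $\Gamma$ and the function $\mathrm{const}-\Lambda_-\circ f_-^{-1}$ inside $\Gamma$ agree on $\Gamma$. By Morera's theorem they form one meromorphic function on the sphere. It vanishes at infinity, and its only pole is a simple pole at $f(w)$. Hence
\[
\Lambda(z)+\frac1{w-z}=\frac{f'(w)}{f(w)-f(z)}.
\]
Differentiating in $z$ gives $C=B_f$. This proves Proposition~\ref{prop:welding}.\qed

\subsection{Arbitrary domains}\label{sec:sufficiency}

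\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
The set of laws of limit fields is closed, by a diagonal argument. The laws of the $\cG_{S,f}$ form a tight family, so they converge whenever the covariances~\eqref{eq:cov} do. It is therefore enough to treat a dense set of pairs $(S,f)$.

First precompose $f$ with M\"obius maps that send $\HH$ onto large hyperbolic discs and tend to the identity. This allows us to assume that $\Omega=f(\HH)$ is a smooth Jordan domain with compact closure in $S$. The covariances of $\cG_{\C,f}$ are then limits of those of $\cG_{\HH,f+\ii t}$ as $t\to+\infty$. So we may assume $S=\HH$.

Join $\Omega$ to the real axis by a thin channel. Add the mirror image, and the real interval at the foot of the channel. The result is a bounded, symmetric, simply connected domain. Exhaust it by the images of concentric discs under a real Riemann map. In this way we obtain symmetric domains $\Omega'$, bounded by analytic Jordan curves, such that $\Omega'\cap\HH$ converges to $\Omega$ in the sense of Carath\'eodory with respect to $f(\ii)$. By Carath\'eodory's kernel theorem, we may assume that $f$ maps $\HH$ onto $\Omega'\cap\HH$.

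Composing $f$ on the left with an element of $\PSL$ does not change~\eqref{eq:cov}. We use this freedom to move a real point of $\Omega'$ to infinity. Then $f=f_0\circ M$, where $f_0$ is as in Proposition~\ref{prop:welding} and $M(z)=(az+b)/(cz+d)$ belongs to $\PSL$.

Take the ensembles of Proposition~\ref{prop:welding} for $f_0$, and put $s_i=M^{-1}(x_i)$. These points are almost surely finite. They form a polynomial ensemble, because $\Delta(M(s))=\Delta(s)\prod_i(cs_i+d)^{1-N}$. Since
\[
\frac{M'(z)}{M(z)-M(s)}=\frac1{z-s}-\frac c{cz+d},
\]
their centred field is $M'(z)\,\cG(M(z))$. It converges to $M'\cdot(\cG_{\HH,f_0}\circ M)=\cG_{\HH,f}$.
\end{proof}

\subsection{Ensembles on a fixed interval}\label{sec:global}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Regard $\cG_\ell$ as a holomorphic function on $V=\widehat\C\setminus[-2,2]$ with values in $L^2$ of the probability space. By~\eqref{eq:var}, its norm is at most $1/(2|\im z|)$. On a circle with a real diameter $[a,b]$, we have $|z-a||z-b|=(b-a)|\im z|$. Apply the maximum principle to $(z-a)(z-b)\cG_\ell$ inside such circles contained in $V$ together with their interiors, and to $(1-R^2/z^2)\cG_\ell$ on $|z|\ge R>2$. It shows that the norm is locally bounded on all of $V$, uniformly in $\ell$.

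So the fields are tight as holomorphic functions on $V$. By the identity theorem, Gaussian convergence on $\HH$ is then equivalent to Gaussian convergence of the Taylor coefficients at infinity. These coefficients are the centred power sums.

Assume this convergence. The limiting covariance $C(z,w)=\sum_{k,l\geq1} c_{kl}z^{-k-1}w^{-l-1}$ is holomorphic on $V^2$. By Theorem~\ref{thm:main}, it equals $B_F$ on $\HH^2$ for some univalent $F$. Fix $w\in\HH$. The differential $(C(z,w)+(z-w)^{-2})\,dz$ on the simply connected domain $V$ has a single pole, without residue. On $\HH$, one of its primitives is $F'(w)/(F(w)-F(z))$. So $F$ continues meromorphically to $V$, and $C=B_F$ there.

As in Step~4 of Section~\ref{sec:rigidity}, $F$ is injective on $V$. Normalize it by a M\"obius map so that $F(z)=z+O(1/z)$. Integrating $C=B_F$ from infinity in both variables gives~\eqref{eq:grunsky} for $F$. The coefficient of $w^{-1}$ in this identity shows that $F=f$.

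Conversely, write a given $f$ as $\phi\circ J^{-1}$, with $\phi$ real and univalent outside the unit disc. For $r>1$, the function $r^{-1}\phi(rJ^{-1}(z))$ satisfies the assumptions of Proposition~\ref{prop:welding}. Let $r\downarrow1$ and choose a diagonal sequence of the resulting ensembles, all of which are supported in $[-2,2]$.
\end{proof}

\end{document}
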